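\documentclass[oneside,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
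\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{stand}[thm]{Standing Assumption}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title[The spectrum on compact geodesic orbit spaces]{The Laplace-Beltrami spectrum on Compact Geodesic Orbit Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Freudenthal formula for the Laplace-Beltrami spectrum from naturally reductive spaces to all compact geodesic orbit spaces, and we show that no further extension exists: the Laplacian of an invariant metric on $G/K$ is a scalar on every isotypic component of $L^2(G/K)$ if and only if the metric is geodesic orbit. To make the formula explicit, we classify the geodesic orbit metrics on $G/K$ for every compact connected Lie group $G$ and every closed subgroup $K$. They are given by quadratic forms $q$ from an explicit list, and the eigenvalues are the numbers $q(\lambda+\rho)-q(\rho)$. As an illustration, we compute the full spectrum of all such metrics on $\Spin(2n+1)/\SU(n)$.
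\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed formulas for the eigenvalues of the Laplacian $\Delta$ are known for few Riemannian manifolds, and most of them are homogeneous. On a compact homogeneous space $G/K$, the Peter-Weyl theorem splits $\Delta$ into infinitely many matrices, one on each space $V_\lambda^K$ of $K$-fixed vectors in an irreducible representation. For normal homogeneous metrics these matrices are scalars, which Freudenthal's formula evaluates. Agricola and Henkel \cite[Thm.\,2.10]{AH} proved such a formula for all naturally reductive metrics, using the Casimir element of an indefinite invariant form. By enlarging $G$, they also obtained the spectrum of many canonical variations \cite[Thm.\,2.23]{AH}; together with Cagliero, they worked this out for the classical $3$-$(\alpha,\delta)$-Sasaki manifolds and for Stiefel manifolds \cite{ACH}. Related formulas for homogeneous fibrations are due to Bettiol, Lauret and Piccione \cite{BLP1}. Our aim is to find all metrics for which the matrices are scalars, and to compute these scalars.

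Let us recall the relevant class of metrics. An invariant Riemannian metric on $G/K$ is called \emph{geodesic orbit} (g.o.) if each geodesic is the orbit of a one-parameter subgroup of $G$ \cite{KV}. Naturally reductive metrics have this property, but the converse fails. Compact g.o.\ spaces have been classified under various restrictions: for fibrations over irreducible symmetric spaces by Tamaru \cite{Tamaru}, for abelian $K$ and semisimple $G$ by Souris \cite{Souris}, and for simple $K$ by Z.~Chen, Nikolayevsky and Nikonorov \cite{CNN}. The case of a simple group $G$ is the subject of a recent preprint by H.~Chen, Z.~Chen, Yan and Zhu \cite{CCYZ}. We make no assumption on $G$ or $K$, and we do not use these classifications.

\medskip
The paper has two parts. The first one proves the main result, Theorem \ref{thm:main}. View the dual of the metric as a quadratic form $H$ on $\fk^\perp\subset\fg$, and let $\xi^+$ be the dominant element conjugate to $\xi\in\fg$. Then the following are equivalent:
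\begin{itemize}
\item the metric is geodesic orbit;
\item $\Delta$ is a scalar on each isotypic component of $L^2(G/K)$;
\item $H(\xi)=q(\xi^+)$ for a form $q$ in an explicit space $\cP(\fg,\fk)$.
\end{itemize}
In this case the eigenvalue on $V_\lambda^K$ is $q(\lambda+\rho)-q(\rho)$. The formula of \cite{AH} is the case of a Weyl group invariant $q$. The remaining forms are built from Table \ref{table}, whose pairs are familiar from \cite{Tamaru,CNN}. The main step is to show that no other forms arise, however $K$ is placed across the factors of $G$. We prove that a g.o.\ form always extends when one removes from $\fk$ an ideal outside a short list (Theorem \ref{thm:extension}). This generalizes Kostant's extension theorem for naturally reductive metrics \cite{Kostant}. The second part evaluates the result, with multiplicities, on $\Spin(2n+1)/\SU(n)$.

Several ideas come from earlier work. We use the geodesic graph of Szenthe \cite{Szenthe} and Kowalski-Vanhecke \cite{KV}, and the index method of Andreev, Vinberg and Elashvili \cite{AVE}, which Losev \cite{Losev} applied to homogeneous spaces. The description of g.o.\ metrics by Poisson commutativity appears in the work of Jovanovi\'c \cite{Jov}. The shape of our formula is suggested by Knop's Harish-Chandra isomorphism for the centre of the algebra of invariant differential operators \cite{Knop}, although the proof does not rely on it.

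\section{The spectrum of a geodesic orbit space}

\begin{stand}
$G$ is a compact connected Lie group and $K\subset G$ is a closed subgroup. We split $\fg=\fz\oplus\bigoplus_j\fg_{(j)}$ into its centre and simple ideals, fix an invariant inner product $\langle\cdot,\cdot\rangle$ and set $\fm=\fk^\perp$. The symbol $\ominus$ denotes orthogonal complements, and $\fg_\xi$, $\fk_\xi$ are the centralizers of $\xi$. We fix a maximal torus $\ft$ and a closed Weyl chamber; $\xi^+$ is the element of the chamber conjugate to $\xi$. Weights are regarded as elements of $\ft$, so that $X\in\ft$ acts on the highest weight vector of $V_\lambda$ by $i\langle\lambda,X\rangle$. Half the sum of the positive roots is denoted by $\rho$.

On a classical ideal we use the standard coordinates $x_1,x_2,\dots$ of $\ft$, with $\sum x_i=0$ for $\su(N)$, and normalize $|x|^2=\sum x_i^2$. Ideals of type $\so(3),\so(5),\so(6)$ are read as $\su(2),\syp(2),\su(4)$. On $\fe_6$ the roots have length $\sqrt2$ and we write $x=\sum x_i\omega_i$ in Bourbaki's numbering.
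\end{stand}

\subsection{Invariant operators and the geodesic orbit condition}

To a quadratic form $H(\xi)=\langle B\xi,\xi\rangle$ on $\fm$, with $B$ symmetric, we attach
\[
\Delta_H=-\sum_{a,b}\langle Be_a,e_b\rangle\,e_ae_b\in U(\fg),
\]
where $(e_a)$ is an orthonormal basis of $\fm$. If $H$ is $K$-invariant, then $\Delta_H$ preserves every $V_\lambda^K$. An invariant metric is given on $\fm$ by $\langle B^{-1}\cdot,\cdot\rangle$, and we call $H$ its \emph{dual form}. On $L^2(G/K)=\overline{\bigoplus V_\lambda^*\otimes V_\lambda^K}$, its Laplacian acts through $\Delta_H$ on the second factors \cite[Prop.\,2.2]{BLP2}. By the geodesic lemma \cite{KV}, the metric is g.o.\ if and only if
\begin{equation}\label{eq:go}
[B\xi,\xi]\in[\fk,\xi]\qquad\text{for all }\xi\in\fm .
\end{equation}
We write $\cQ(\fg,\fk)$ for the vector space of all quadratic forms on $\fm$, definite or not, which satisfy \eqref{eq:go}.

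\begin{lem}\label{lem:tangent}
Let a compact group act orthogonally on a Euclidean space, and let $v$ be a polynomial vector field. If $v$ annihilates all invariant polynomials, for instance if it is tangent to the orbits on a non-empty open set, then its flow preserves every orbit. In particular, $v$ is tangent to all orbits.
\end{lem}
\begin{proof}
The invariant polynomials are constant along the flow and separate the orbits.
\end{proof}

\begin{lem}\label{lem:conj}
A form $H\in\cQ(\fg,\fk)$ takes equal values on $G$-conjugate elements of $\fm$.
\end{lem}
\begin{proof}
We may assume $K$ connected. The moment map $T^*(G/K)=G\times_K\fm\to\fg$, $[a,\xi]\mapsto\Ad_a\xi$, is proper, so its fibres are connected \cite[Thm.\,1.1]{LMTW}. Hence $O\cap\fm$ is connected for each adjoint orbit $O$. Being a real algebraic set, it is connected by piecewise smooth paths. The velocity of such a path has the form $[Y,\xi]\in\fm$, which means that $Y\perp[\fk,\xi]$. By \eqref{eq:go}, $\langle B\xi,[Y,\xi]\rangle=\langle Y,[\xi,B\xi]\rangle=0$.
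\end{proof}

\subsection{The Freudenthal formula for geodesic orbit spaces}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{clcc}
\toprule
& pair & linear form $\ell$ & quadratic form $\kappa$\\
\midrule
1 & $(\su(n+p),\su(n))$, $1\le p<n$ & $\frac{x_{p+1}+\dots+x_n}{n-p}$ & --\\
2 & $(\su(2n+1),\syp(n))$, $n\ge2$ & $\sum_i x_{2i}$ & $\sum_i x_{2i}^2$\\
3 & $(\so(4n+2),\su(2n+1))$, $n\ge2$ & $x_{2n+1}$ & --\\
4 & $(\fe_6,\so(10))$ & $x_1-x_6$ & --\\
5 & $(\syp(n+1),\syp(n))$, $n\ge1$ & -- & $(x_1-x_2)^2$\\
6 & $(\so(2n+1),\su(n))$, $n\ge3$ & -- & $\sum_i x_{2i}^2$\\
7 & $(\so(8+p),\spin(7))$, $p=1,2,3$ & -- & $\big(\frac{x_{p+1}+\dots+x_4}{4-p}\big)^2$\\
8 & $(\so(7+p),\fg_2)$, $p=1,2$ & -- & $\big(\frac{x_{p+1}+\dots+x_3}{3-p}\big)^2$\\
\bottomrule
\end{tabular}
\medskip
\caption{The special pairs, with their standard embeddings. For $(\so(8),\fg_2)$, the two images of $\kappa$ under triality are included as well.}
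\label{table}
\end{table}

\begin{dfn}
An ideal $\fg_{(j)}$ is \emph{special} if it contains an ideal $\fk_{(j)}$ of $\fk$ such that $(\fg_{(j)},\fk_{(j)})$ occurs in Table \ref{table}. We let $\cP(\fg,\fk)$ be the space of quadratic forms on $\ft$ spanned by
\begin{enumerate}
\item[(a)] the squared norms of the components in the ideals $\fg_{(j)}$,
\item[(b)] the products of two linear forms, each of which belongs to $\fz^*$ or is the form $\ell$ of a special ideal,
\item[(c)] the forms $\kappa$ of the special ideals.
\end{enumerate}
\end{dfn}

\begin{thm}[Freudenthal formula and classification]\label{thm:main}
For each $q\in\cP(\fg,\fk)$, the function $\xi\mapsto q(\xi^+)$ is a $K$-invariant quadratic form on $\fm$. For an invariant metric on $G/K$ with dual form $H$, the following are equivalent:
\begin{enumerate}
\item[(i)] The metric is geodesic orbit.
\item[(ii)] The Laplacian acts as a scalar on each $G$-isotypic component of $L^2(G/K)$.
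\item[(iii)] There is $q\in\cP(\fg,\fk)$ such that $H(\xi)=q(\xi^+)$ for all $\xi\in\fm$.
\end{enumerate}
In this case the spectrum consists of the numbers
\[
\eta(\lambda)=q(\lambda+\rho)-q(\rho),\qquad V_\lambda^K\neq0,
\]
and $\lambda$ contributes the multiplicity $\dim V_\lambda\cdot\dim V_\lambda^K$.
\end{thm}

\begin{rem}
Taking for $G$ the identity component of the isometry group, we see that the theorem covers every compact geodesic orbit manifold. As in \cite{AH}, the numbers $\dim V_\lambda^K$ have to be obtained from branching rules. The proof does not use that $H$ is positive definite.
\end{rem}

We begin with the entries of the table.

\begin{prop}\label{prop:rows}
Let $(\fg,\fk)$ be a pair from Table \ref{table}.
\begin{enumerate}
\item In rows 1--4 we have $\ell(\rho)=0$, and there is $Z\in\fm$ centralizing $\fk$ such that $\ell(\xi^+)=\langle Z,\xi\rangle$ on $\fm$ and $Z$ acts on $V_\lambda^{\fk}$ by $i\ell(\lambda)$.
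\item For each listed $\kappa$, the function $H_\kappa(\xi)=\kappa(\xi^+)$ is a quadratic form on $\fm$, and $\Delta_{H_\kappa}$ acts on $V_\lambda^{\fk}$ by $\kappa(\lambda+\rho)-\kappa(\rho)$.
\end{enumerate}
\end{prop}
\begin{proof}
The equality $\ell(\rho)=0$ is immediate. Except in rows 4 and 5, we use a block subalgebra $\fl\supset\fk$ of the form $\fu(N-p)\subset\fu(N)$ or $\so(N-p)\subset\so(N)$. Representations of $\su(N)$ are extended to $\fu(N)$ with trivial central action. We treat two situations at once:
\begin{itemize}
\item $x=\xi^+$ for some $\xi\in\fm$, and $y$ is the dominant element of the $\fl$-block $\xi_\fl$;
\item $x=\lambda$, and $y$ is the highest weight of an $\fl$-constituent of $V_\lambda$ with a non-zero $\fk$-fixed vector.
\end{itemize}
In both, $x_i\ge y_i\ge x_{i+p}$, with absolute values in the orthogonal case. This is Cauchy's interlacing theorem in the first situation and the classical branching rule \cite[Sec.\,8.1]{GW} in the second. On $\fk$-fixed vectors, the operator attached to the form $|\xi_\fl|^2$ is the Casimir operator of $\fl$.

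\emph{Row 1.} For $\fl=\fu(n)$ we have $y=(t,\dots,t)$, hence $x_{p+1}=\dots=x_n=t$. Take for $Z$ the traceless part of $\frac1n\diag(iI_n,0)$.

\emph{Row 2.} For $\fl=\fu(2n)$ we have $y=(t_1,t_1,\dots,t_n,t_n)$, hence $x_{2i}=t_i$. Take for $Z$ the traceless part of $\frac12\diag(iI_{2n},0)$. Moreover $H_\kappa=\frac12|\xi_\fl|^2$, the Casimir eigenvalue is $2\sum t_i(t_i+2n+2-4i)$, and $2\rho_{2i}=2n+2-4i$.

\emph{Rows 3 and 6.} Let $J=(1,\dots,1)$ span the centralizer of $\su(N)$ in $\so(2N)$, and put $m=\lfloor N/2\rfloor$. An element $tJ+v$ with $v\perp\fu(N)$ is conjugate to
\begin{equation}\label{eq:shape}
(t_1,t_1,\dots,t_m,t_m)\quad\text{or}\quad(t_1,t_1,\dots,t_m,t_m,t),\qquad t_1\ge\dots\ge t_m\ge|t|,
\end{equation}
for even or odd $N$, respectively. Indeed, the normal form of $v$ lies in a sum of $m$ blocks $\so(4)$. In each block the components of $J$ and $v$ are orthogonal elements of the same ideal $\su(2)$, so that $t_i^2=t^2+v_i^2$. By Schlichtkrull's theorem \cite{Schl}, an irreducible $\so(2N)$-module has a non-zero $\su(N)$-fixed vector on which $J$ acts by $iNt$ if and only if its highest weight has the form \eqref{eq:shape} with all $t_i-t$ integral. This vector is then unique up to scale. Row 3 follows with $Z=J/N$.

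In row 6, interlacing with $\fl=\so(2n)$ gives $x_{2i}=t_i$. Thus $2H_\kappa=|\xi_\fl|^2$ for even $n$, and $2H_\kappa=|\xi_\fl|^2-\langle J/n,\xi\rangle^2$ for odd $n$. In both cases the corresponding operator acts by $2\sum t_i(t_i+2n+1-4i)$, and $2\rho_{2i}=2n+1-4i$.

\emph{Rows 7 and 8.} For $\fl=\so(8)$ we have $y=(t,t,t,\pm t)$, and for $\fl=\so(7)$ we have $y=(t,t,t)$. All coordinates of $x$ occurring in $\kappa$ therefore equal $t$. With $d=4$ or $d=3$, respectively, $H_\kappa=|\xi_\fl|^2/d$ and the Casimir eigenvalue is $d\,t(t+3)$. The mean of the relevant coordinates of $2\rho$ is $3$. The other two forms for $(\so(8),\fg_2)$ are obtained by applying a triality automorphism fixing $\fg_2$.

\emph{Row 5.} Under $\Sp(n)\times\Sp(1)$, each $\xi\in\fm$ is conjugate to a complex block $\left(\begin{smallmatrix}0&r\\-r&it\end{smallmatrix}\right)$ with $t\ge0$. Hence $x_1-x_2=t$ and $H_\kappa=|\xi_{\syp(1)}|^2$. The $\syp(1)$-module $V_\lambda^\fk$ is zero or irreducible of highest weight $k=\lambda_1-\lambda_2$ (see \cite{BLP2}). Its Casimir eigenvalue is $(k+1)^2-1$, and $\rho_1-\rho_2=1$.

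\emph{Row 4.} The centralizer of $\fk$ is spanned by $\omega_1$. The Hermitian symmetric pair $(\fe_6,\fk\oplus\R\omega_1)$ has the strongly orthogonal roots $\gamma_1=\omega_2$ and $\gamma_2=\omega_1+\omega_6-\omega_2$, and $\omega_1=\frac12(\omega_1-\omega_6)+\frac12(\gamma_1+\gamma_2)$. Arguing as for \eqref{eq:shape} in the two root subalgebras, we find that $t\omega_1+v$, $v\perp\fk\oplus\R\omega_1$, is conjugate to
\[
\tfrac t2(\omega_1-\omega_6)+\tfrac{r_1}2\gamma_1+\tfrac{r_2}2\gamma_2=\tfrac{r_2+t}2\,\omega_1+\tfrac{r_1-r_2}2\,\omega_2+\tfrac{r_2-t}2\,\omega_6,\qquad r_1\ge r_2\ge|t|.
\]
So $\ell(\xi^+)=t=\langle Z,\xi\rangle$ for $Z=\frac34\omega_1$. If $V_\lambda^\fk\ne0$, then $\lambda$ is a combination of $\omega_1,\omega_2,\omega_6$, and $\omega_1$ acts on $V_\lambda^\fk$ by $\frac43i(\lambda_1-\lambda_6)$; see \cite{Schl} or \cite[Tables 1.4, 1.6]{Losev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for {\rm(i)}$\Rightarrow${\rm(iii)}]
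Choose one ideal $\fk_{(j)}$ in each special ideal, and let $\fk_*$ be their sum. By Proposition \ref{prop:rows}, $H_*(\xi)=q(\xi^+)$ is a quadratic form on $\fk_*^\perp\supset\fm$. Its restriction $H$ to $\fm$ is clearly $K$-invariant. The operator $\Delta_{H_*}$ acts on $V_\lambda^{\fk_*}$ by $q(\lambda+\rho)-q(\rho)$. For the forms (a) this is Freudenthal's formula, and for (b) and (c) it follows from Proposition \ref{prop:rows}. The orthogonal projection $P$ onto $V_\lambda^K$ satisfies $PX=XP=0$ for $X\in\fk$. Hence $P\Delta_{H_*}P=P\Delta_HP$, which proves (iii)$\Rightarrow$(ii) and the formula for the spectrum.

Assume (ii). Every $K$-invariant polynomial $F$ on $\fm$ is the principal symbol of an invariant differential operator. This operator preserves the isotypic components, so it commutes with $\Delta$. Thus the Poisson bracket of the symbols vanishes:
\[
0=\langle\xi,[\nabla H(\xi),\nabla F(\xi)]\rangle=2\langle[\xi,B\xi],\nabla F(\xi)\rangle .
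\]
Since $H$ is $K$-invariant, $[\xi,B\xi]$ lies in $\fm$. Lemma \ref{lem:tangent} now gives \eqref{eq:go}.
\end{proof}

The implication (i)$\Rightarrow$(iii) takes up the next four subsections. It only concerns Lie algebras, so we assume there that $K$ is connected.

\subsection{Digression: large subalgebras}

We write $h(\fv)$ for the dual Coxeter number of a simple algebra and $\iota(\fv,\fw)$ for the Dynkin index of an embedding. As a $\fv$-module, $\fw$ has a trace form which is $\iota(\fv,\fw)h(\fw)/h(\fv)$ times the Killing form of $\fv$. A simple subalgebra $\fv$ of a simple algebra $\fw$ is called \emph{large} if $2h(\fv)>\iota(\fv,\fw)h(\fw)$.

\begin{prop}[{\cite[Lem.\,3.3, Prop.\,3.5, Cor.\,3.8]{Losev}}]\label{prop:large}
If $\fv\subsetneq\fw$ are simple, then $h(\fv)<h(\fw)$. Up to automorphisms, the pairs $(\fw,\fv)$ with $\fv$ proper and large are those of Table \ref{table} and the following:
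\begin{enumerate}
\item[(A)] $(\su(2n),\syp(n))$ for $n\ge2$, $(\so(n+1),\so(n))$ for $n\ge6$, $(\so(7),\fg_2)$, $(\fg_2,\su(3))$, $(\ff_4,\so(9))$, $(\fe_6,\ff_4)$;
\item[(B)] $(\syp(n+p),\syp(n))$ for $2\le p\le n$, $(\so(n+p),\so(n))$ for $2\le p\le n-3$, $(\so(4n),\su(2n))$ for $n\ge3$, $(\fe_7,\fe_6)$, $(\fe_7,\so(12))$, $(\fe_8,\fe_7)$;
\item[(C)] $(\ff_4,\so(8))$, $(\ff_4,\so(7))$, $(\fe_6,\so(9))$.
\end{enumerate}
Commuting large subalgebras occur only for $\syp(n)\oplus\syp(n)\subset\syp(2n)$.
\end{prop}

\begin{dfn}
The \emph{core} $\fk_0$ of $\fk$ is the sum of all simple ideals of $\fk$ which are large subalgebras of some $\fg_{(j)}$, and of all $\fk\cap\fg_{(j)}$ for which $(\fg_{(j)},\fk\cap\fg_{(j)})\cong(\syp(n+p),\syp(n)\oplus\syp(p))$.
\end{dfn}

For $\xi\in\fm$, let $N_\xi=\fm\ominus[\fk,\xi]$ be the slice representation.

\begin{lem}\label{lem:core}
Let $\fv$ be a simple ideal of $\fk_\xi$. Assume that $N_\xi$ is a trivial $\fv$-module, or that $\fv$ is $\su(n)$ or $\syp(n)$ and $N_\xi$ is the sum of a trivial module and one copy of $\C^n$ or $\mathbb H^n$, respectively. Then $\fv\subset\fk_0$.
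\end{lem}
\begin{proof}
Put $\varepsilon=0$ in the first case and $\varepsilon=1$ in the second. The trace form of $N_\xi$ is $\varepsilon/h(\fv)$ times the Killing form of $\fv$. Projection to $\fm$ embeds $\fg_\xi/\fk_\xi$ into $N_\xi$. So $\fg_\xi$ contains the adjoint module of $\fv$ only once, and $\fv$ lies in a single simple ideal $\fw$ of $\fg_\xi$. Moreover $\iota(\fv,\fw)h(\fw)\le h(\fv)+1$, which forces $\iota(\fv,\fw)=1$. The algebra $\fw$ is generated by root subalgebras of $\fg$. Hence it lies in one ideal $\fg_{(j)}$, and $\iota:=\iota(\fv,\fg_{(j)})$ is a ratio of squared root lengths.

Let $\fk_1,\fk_2,\dots$ be the simple ideals of $\fk$ to which $\fv$ projects non-trivially. They lie in the ideal $\fk\cap\fg_{(j)}$. With $\iota_i=\iota(\fv,\fk_i)$ and $e_i=\iota(\fk_i,\fg_{(j)})$ we have $\iota=\sum\iota_ie_i$. Comparing trace forms in $\fg\cong\fk\oplus\fk/\fk_\xi\oplus N_\xi$ yields
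\begin{equation}\label{eq:index}
\sum_i\iota_i\big(2h(\fk_i)-e_i\,h(\fg_{(j)})\big)=h(\fv)-\varepsilon>0 .
\end{equation}
So one of the ideals, say $\fk_1$, is large. If it is the only one, we are done.

Otherwise $\iota\ge2$, so $\fg_{(j)}$ is not simply laced, and $\fk_1$ has a non-abelian centralizer in it. By Proposition \ref{prop:large}, $(\fg_{(j)},\fk_1)$ is $(\so(n+p),\so(n))$, $(\so(11),\spin(7))$ or $(\syp(n+p),\syp(n))$. Thus $\iota=2$, there are exactly two ideals, and $\iota_i=e_i=1$. Now \eqref{eq:index} says that $h(\fk_1)+h(\fk_2)>h(\fg_{(j)})$. A block $\so(3)$ has index $2$, which excludes the second pair and gives $p\ge4$ for the first. There $h(\fk_1)+h(\fk_2)\le(n-2)+(p-2)$, a contradiction. For the third pair we get $h(\fk_2)\ge p+1$, so $\fk_2=\syp(p)$ and $\fk_1\oplus\fk_2\subset\fk_0$.
\end{proof}

\subsection{The geodesic graph}

Fix $H\in\cQ(\fg,\fk)$. For $\xi\in\fm$ let $a(\xi)$ be the unique element of $\fk\ominus\fk_\xi$ such that
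\[
\varphi(\xi):=B\xi+a(\xi)\in\fg_\xi .
\]
The map $a$ is $K$-equivariant and homogeneous of degree one. On the union of the principal $K$-orbits it is smooth and given by rational functions. Let $\fm^\circ$ be the open dense set of principal points at which $\dim\fg_\xi$ is minimal.

\begin{lem}\label{lem:generic}
Let $\xi\in\fm^\circ$. Then $[\fk_\xi,\fk_\xi]\subset\fk_0$, and
\begin{equation}\label{eq:equiv}
d\varphi_\xi([Y,\xi])=[Y,\varphi(\xi)]\qquad\text{for all }Y\in\fg\text{ with }[Y,\xi]\in\fm .
\end{equation}
\end{lem}
\begin{proof}
The first claim follows from Lemma \ref{lem:core}, as the slice representation is trivial. Next we use an argument of Duflo and Vergne. For $\zeta\in\fm$, the rank of the form $\langle\xi+t\zeta,[\cdot,\cdot]\rangle$ on $\fg$ is maximal at $t=0$. Hence $\langle\zeta,[\cdot,\cdot]\rangle$ vanishes on the kernel $\fg_\xi$. This shows $[\fg_\xi,\fg_\xi]\subset\fk_\xi$. Therefore $\fg_\xi\ominus\fk_\xi$, which contains $\varphi(\xi)$, is central in $\fg_\xi$.

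Let $\sigma\colon\fg\to\R^d$ be given by generators of the invariant polynomials. Their gradients at $\xi$ span the centre of $\fg_\xi$, so $\sigma|_\fm$ has the constant rank $\dim\fg_\xi-\dim\fk_\xi$ on $\fm^\circ$. By Lemma \ref{lem:conj}, $H$ is constant on the fibres of $\sigma|_\fm$. Near $\xi$ we can thus write $H=2F|_\fm$, where $F=f\circ\sigma$ with $f$ smooth. For $\xi'\in\fm$ near $\xi$, the gradient $\nabla F(\xi')$ is central in $\fg_{\xi'}$ and has $\fm$-component $B\xi'$. So $\varphi(\xi')$ is its component orthogonal to $\fk_{\xi'}$.

For $Y\in\fk$, \eqref{eq:equiv} holds by equivariance. We may therefore assume that $\zeta=[Y,\xi]\in N_\xi$. Then $\fk_{\xi+t\zeta}=\fk_\xi$ for small $t$. Let $\Pi$ be the orthogonal projection onto $\fk_\xi$. Since $\nabla F$ is $G$-equivariant and $[Y,X]\perp\fg_\xi$ for every central $X\in\fg_\xi$, we get
\[
d\varphi_\xi(\zeta)=(1-\Pi)[Y,\nabla F(\xi)]=[Y,\nabla F(\xi)].
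\]
Finally, $X=\nabla F(\xi)-\varphi(\xi)\in\fk_\xi$ is central in $\fg_\xi$ and commutes with $\zeta$. So $[Y,X]$ both lies in $\fg_\xi$ and is orthogonal to it. Hence $[Y,X]=0$.
\end{proof}

\begin{prop}\label{prop:linear}
Let $\fs$ be an ideal of $\fk$ orthogonal to $\fk_0$. Then $a_\fs=\pr_\fs\circ\,a$ agrees on $\fm^\circ$ with a $K$-equivariant linear map $L\colon\fm\to\fs$.
\end{prop}
\begin{proof}
\emph{Step 1.} Let $\xi_0\in\fm$ have isotropy group $K_{\xi_0}$ with Lie algebra $\fj$. Write $N_{\xi_0}=N_0\oplus N_1$, where $N_0$ is the fixed subspace, and assume that $K_{\xi_0}$ is transitive on the unit sphere of $N_1$. We show that $a_\fs$ extends smoothly from the principal points to a neighbourhood of $\xi_0$. By equivariance, it is enough to do so on the slice.

Let $\xi=\xi_0+x_0+x$ with small $x_0\in N_0$ and $x\in N_1$. Then $\fm=[\fk\ominus\fj,\xi]\oplus N_{\xi_0}$, so
\[
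[\xi,B\xi]=[u,\xi]+w,\qquad u\in\fk\ominus\fj,\quad w\in N_{\xi_0},
\]
with analytic $K_{\xi_0}$-equivariant functions $u,w$ of $(x_0,x)$. For $x\ne0$ we have $\fk_\xi=\fj_x$ and $a(\xi)=u+b$, where $b\in\fj\ominus\fj_x$ solves $[b,x]=w$. In particular, $w(x_0,\cdot)$ is an invariant vector field on each sphere in $N_1$. If $w=0$, then $b=0$ and there is nothing to prove.

Otherwise, by the classification of transitive actions on spheres \cite[7.13]{Besse}, $\fj$ acts on $N_1$ through $\fu(1)$, $\su(n)$, $\fu(n)$, $\syp(n)$ or $\syp(n)\oplus\fu(1)$ in the standard way. So $\fj=\fj_0\oplus\fv\oplus\fc$ orthogonally, where $\fj_0$ acts trivially, $\fv$ is $0$, $\su(n)$ or $\syp(n)$, and $\dim\fc\le1$. We have $b\in\fv\oplus\fc$, and $\fv\perp\fs$ by Lemma \ref{lem:core}. It remains to show that the $\fc$-component of $b$ is smooth.

Let $\fc=\R Z$ with $|Z|=1$. Then all invariant vector fields on the sphere are multiples of $[Z,x]$. So $w=c\,[Z,x]$, where $c$ is an analytic function of $x_0$ and $|x|^2$. Hence $b=c\,(Z-\pr_{\fj_x}Z)$, with $\fc$-component $c\,(1-|\pr_{\fj_x}Z|^2)Z$. By transitivity, $|\pr_{\fj_x}Z|$ does not depend on $x\neq0$. This completes Step 1.

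\emph{Step 2.} Let $f=|\nabla^2a_\fs|^2$ be the squared norm of the second derivative. It is an invariant rational function, homogeneous of degree $-2$. We use the following facts on the normal variety $X=\fm^\C/\!\!/K^\C$ \cite{Luna}, \cite[\S5]{Schwarz}. It has a finite stratification by the isotropy types of closed orbits. Each stratum is the image of a Zariski open subset of $(\fm^{K_{\xi_0}})^\C$ for some $\xi_0\in\fm$, whose real points are Zariski dense and have isotropy group $K_{\xi_0}$. Its codimension is the cohomogeneity of $K_{\xi_0}$ on $N_1$. Over the open stratum $N_1=0$, so all orbits there are closed and have conjugate isotropy groups.

In particular, $f$ is a rational function on $X$. Over the open stratum, $\fk^\C_\xi$ has constant dimension and is non-degenerate for $\langle\cdot,\cdot\rangle$. So the linear equations defining $a$ have a unique holomorphic solution there, and $f$ is regular. If $f$ had a pole along a stratum of codimension one, it would be unbounded near a generic real point $\xi_0$ above that stratum. This contradicts Step 1. By normality, $f$ is regular on $X$, hence a polynomial on $\fm$. As its degree is negative, it vanishes. Thus the rational map $a_\fs$ is affine, and by homogeneity it is linear.
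\end{proof}

\subsection{Extension to the core}

We need a consequence of the theorem of Ochiai and Takahashi \cite{OT}: the Killing fields of a left-invariant metric on a compact simple Lie group are sums of left- and right-invariant fields.

\begin{lem}\label{lem:ideal}
Let a compact connected group $\widehat S$ act effectively on a manifold $O$. Let $S\subset\widehat S$ be a connected simple subgroup which acts transitively with abelian isotropy algebra. Then $\fs$ is an ideal of $\widehat\fs$.
\end{lem}
\begin{proof}
We may assume that $\widehat S$ is semisimple. Let $R$ be the identity component of an isotropy group of $\widehat S$, and put $O'=\widehat S/[R,R]$. The groups $\pi_1(O')$ and $\pi_2(O')$ are finite. The torus $T=R/[R,R]$ acts on $O'$ from the right, and $S\times T$ is transitive. So $O'\to O'/S$ is a bundle with connected fibres over a torus, which must be a point. Hence $O'=S/S_1$. The identity component of $S_1$ is a torus, and it is trivial because $\pi_2(O')$ is finite. An $\widehat S$-invariant metric on $O'$ thus lifts to a left-invariant metric on the universal covering group of $S$. The algebra $\widehat\fs$ embeds into its Killing algebra, in which $\fs$ is an ideal by \cite{OT}.
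\end{proof}

\begin{thm}\label{thm:extension}
Every $H\in\cQ(\fg,\fk)$ is the restriction of a form in $\cQ(\fg,\fk_0)$.
\end{thm}
\begin{proof}
Suppose $\fk\ne\fk_0$. Choose an orthogonal decomposition $\fk=\fk'\oplus\fs$ into ideals such that $\fk'\supset\fk_0$ belongs to a closed connected subgroup $K'$, and $\fs$ is simple or one-dimensional. The core of $\fk'$ is again $\fk_0$. By induction, it suffices to extend $H$ to a form in $\cQ(\fg,\fk')$.

Take $L$ from Proposition \ref{prop:linear}, let $L^*\colon\fs\to\fm$ be its adjoint, and put $\psi=B+L$. For $\xi\in\fm^\circ$ we have $\varphi(\xi)-\psi\xi\in\fk'$, so
\begin{equation}\label{eq:order0}
[\psi\xi,\xi]\in[\fk',\xi].
\end{equation}
For $X\in\fs$ define the linear map
\[
D_X\xi=[\psi\xi,X]+[L^*X,\xi].
\]
Pairing \eqref{eq:equiv} with $X$ and using $[\fk',X]=0$, we find $\langle Y,[\xi,L^*X]\rangle=\langle Y,[\psi\xi,X]\rangle$ for all $Y\perp[\fk,\xi]$. This means $D_X\xi\in[\fk,\xi]$ for $\xi\in\fm^\circ$. So $D_X$ is an endomorphism of $\fm$, and by Lemma \ref{lem:tangent} its flow preserves all $K$-orbits. Moreover, $D_X$ commutes with $K'$, and $[\ad X',D_X]=D_{[X',X]}$ for $X'\in\fs$.

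Consider the compact group of all orthogonal maps of $\fm$ which commute with $K'$ and preserve every $K$-orbit. Its identity component acts on the connected manifold of principal $K'$-orbits, with the same orbits as $K/K'$. Let $\widehat S$ be its effective quotient for this action. Then $\widehat\fs$ contains the classes of $\ad X$ and $D_X$, and $\widehat S$ is effective on each of its principal orbits. Choose such an orbit $O$ through the class of a point $\xi\in\fm^\circ$. The isotropy algebra of $\fs$ there is $\pr_\fs\fk_\xi$, which is abelian by Lemma \ref{lem:generic}.

If $\dim\fs=1$, then $O$ is a point or a circle, and $\widehat\fs$ is the image of $\fs$. If $\fs$ is simple, it is an ideal of $\widehat\fs$ by Lemma \ref{lem:ideal}. The $\fs$-equivariant map $X\mapsto D_X$ then takes values in this ideal, so it is a scalar by Schur's lemma. In both cases there is $c\in\R$ such that $D_X+c\ad X$ vanishes in $\widehat\fs$. By Lemma \ref{lem:tangent},
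\begin{equation}\label{eq:order1}
D_X\xi+c[X,\xi]\in[\fk',\xi]\qquad\text{for all }X\in\fs,\ \xi\in\fm .
\end{equation}

Now define $B'(\xi+X)=\psi\xi+L^*X+cX$ on $(\fk')^\perp=\fm\oplus\fs$. This operator is symmetric, and its quadratic form extends $H$. By equivariance, $[X,L^*X]=L^*[X,X]=0$. Hence
\[
[B'(\xi+X),\xi+X]=[\psi\xi,\xi]+D_X\xi+c[X,\xi].
\]
For $\xi\in\fm^\circ$, this lies in $[\fk',\xi]=[\fk',\xi+X]$ by \eqref{eq:order0} and \eqref{eq:order1}. Lemma \ref{lem:tangent} extends the conclusion to all $\xi$.
\end{proof}

\subsection{The classification}

Put $\fm_j=\fg_{(j)}\ominus(\fk_0\cap\fg_{(j)})$, so that $\fk_0^\perp=\fz\oplus\bigoplus_j\fm_j$. Let $\cL_j$ and $\cQ_j$ be the spaces of linear and quadratic forms on $\fm_j$ which take equal values on conjugate elements.

\begin{prop}\label{prop:base}
If $(\fg_{(j)},\fk_0\cap\fg_{(j)})$ occurs in Table \ref{table}, then $\cL_j$ is spanned by $\ell(\xi^+)$, and $\cQ_j$ by $|\xi|^2$, $\ell(\xi^+)^2$ and the forms $H_\kappa$; absent entries are omitted. In all other cases $\cL_j=0$ and $\cQ_j=\R|\xi|^2$.
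\end{prop}
\begin{proof}
We drop the index $j$, write $(\fg,\fk)$ for the pair and assume $\fm\neq0$. All forms in question are invariant under the normalizer of $\fk$, whose Lie algebra we call $\fn$. Below, summands are irreducible summands of $\fm$ under the normalizer. Since squares of elements of $\cL$ lie in $\cQ$, the equality $\cQ=\R|\xi|^2$ implies $\cL=0$.

We go through Proposition \ref{prop:large}. For $\fk=0$, for $(\syp(n+p),\syp(n)\oplus\syp(p))$ and in the cases (A), there is only one summand.

In the cases (B) there are two inequivalent summands, $\fn\ominus\fk$ and $\fn^\perp$. It suffices to find a non-zero element of the first which is conjugate to an element of the second. In the first two families take an elementary rotation $E_{ab}-E_{ba}$. For $(\so(4n),\su(2n))$ take $J$ and use \eqref{eq:shape}. For $(\fe_7,\fe_6)$, the symmetric pair $(\fg,\fn)$ is of tube type: the centre of $\fn$ is spanned by the sum of three strongly orthogonal coroots, which is conjugate into $\fn^\perp$. For the last two pairs, both summands contain real root vectors, and all roots are conjugate.

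We turn to (C). For $(\ff_4,\so(8))$, the normalizer permutes the three inequivalent $8$-dimensional modules, so there is one summand. For $(\ff_4,\so(7))$, the summands are $\R$, $\R^7\otimes\R^2$ and $\R^8\otimes\R^2$. By the previous case, $H\in\cQ$ is a multiple of $|\xi|^2$ on $\so(8)^\perp$, and this space meets all three. For $(\fe_6,\so(9))$, the summands are $\R$, $\R^9$ and $\R^{16}\otimes\R^2$, and the same argument applies with $\ff_4^\perp=\R\oplus\R^9\oplus\R^{16}$.

For the pairs of the table, the stated forms lie in $\cL$ and $\cQ$ by Proposition \ref{prop:rows}. The expressions found in its proof show that they are linearly independent. So it is enough to bound the dimensions.
\begin{itemize}
\item In rows 3, 4, 5, and in rows 1 and 7 with $p=1$, there are two inequivalent summands. In row 2 there are three.
\item For $(\so(8),\fg_2)$ we have $\fm=\R^7\otimes\R^2$, with a three-dimensional space of invariant forms. The three $H_\kappa$ belong to three different lines in $\R^2$, so they span it.
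\item In the remaining cases there are three inequivalent summands, and a non-zero element of one of them is conjugate into the sum of the other two. Hence $\dim\cQ\le2$. In rows 1, 7 and 8, take an elementary rotation in $\fn\ominus\fk$. In row 6, take $J$. For even $n$ use \eqref{eq:shape}. For odd $n$, $J$ is conjugate to the sum of an element $v\in\so(2n-2)\ominus\fu(n-1)$ with all $v_i=1$ and the rotation in the last two coordinates.
\end{itemize}
Finally, the normalizer fixes at most one line in $\fm$. In rows 1--4 it is $\R Z$. In the other rows, each fixed vector is conjugate to its negative, so $\cL=0$.
\end{proof}

\begin{proof}[Proof of {\rm(i)}$\Rightarrow${\rm(iii)} in Theorem \ref{thm:main}]
By Theorem \ref{thm:extension}, $H$ extends to a form $H_0\in\cQ(\fg,\fk_0)$. By Lemma \ref{lem:conj}, $H_0$ takes equal values on conjugate elements, so $H_0|_{\fm_j}\in\cQ_j$. If $\zeta$ lies in the sum of $\fz$ and the $\fm_i$ with $i\ne j$, then
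\[
\xi\mapsto H_0(\xi+\zeta)-H_0(\xi)-H_0(\zeta),\qquad\xi\in\fm_j,
\]
belongs to $\cL_j$. Hence the mixed terms of $H_0$, as well as $H_0|_\fz$, are sums of products of elements of $\fz^*\oplus\bigoplus_j\cL_j$. Proposition \ref{prop:base} now gives $H_0(\xi)=q(\xi^+)$ with $q\in\cP(\fg,\fk)$.
\end{proof}

\begin{cor}
If $\fg$ has no special ideal, then every g.o.\ metric on $G/K$ is naturally reductive with respect to $G$.
\end{cor}
\begin{proof}
In this case $q(\xi^+)=\langle\widetilde B\xi,\xi\rangle$ for a symmetric $G$-equivariant endomorphism $\widetilde B$ of $\fg$. As $B=\pr_\fm\widetilde B|_\fm$ is invertible, $\widetilde B\fm$ is a reductive complement of $\fk$. Since $[\widetilde B\xi,\xi]=0$, each of its elements generates a geodesic through the origin. This is natural reductivity.
\end{proof}

\begin{exa}
For the Aloff-Wallach manifold $\SU(3)/S^1$ there is no special ideal. So the Laplacian is a scalar on all $\SU(3)$-isotypic components only for multiples of the standard metric. For any other metric, a formula of Freudenthal type requires a larger group, such as the group $\SU(3)\times\SO(3)$ used in \cite{AH}.
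\end{exa}

\begin{exa}
Let $G=\Spin(11)\times\Sp(n+1)$ and $\fk=\spin(7)\oplus\syp(n)\oplus\su(2)$, with $\su(2)$ embedded diagonally in the centralizer $\so(3)\oplus\syp(1)$ of the first two ideals. Then $\fm=\R^7\oplus(\R^8\otimes\R^3)\oplus\mathbb H^n\oplus\R^3$. The two squared norms and the forms $\kappa$ of rows 7 and 5 are independent on $\fm$. Hence all invariant metrics are g.o. For spherical highest weights $(\lambda,\mu)$, their eigenvalues are
\[
c_1\langle\lambda,\lambda+2\rho\rangle+c_2\langle\mu,\mu+2\rho\rangle+c_3\lambda_4(\lambda_4+3)+c_4(\mu_1-\mu_2)(\mu_1-\mu_2+2),
\]
where $c_1,\dots,c_4$ are the coefficients of the dual form.
\end{exa}

\section{\texorpdfstring{The spectrum of $\Spin(2n+1)/\SU(n)$}{The spectrum of Spin(2n+1)/SU(n)}}

Let $n\ge3$, so that $\fm=\C^n\oplus\Lambda^2\C^n\oplus\R J$. By row 6, the g.o.\ metrics come from the forms
\[
q(x)=\alpha\sum_{i\text{ odd}}x_i^2+\beta\sum_{i\text{ even}}x_i^2 .
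\]
Evaluating $q(\xi^+)$ on the three summands, we obtain the metrics
\[
g_{\alpha,\beta}=\frac1\alpha\,\langle\cdot,\cdot\rangle|_{\C^n}+\frac2{\alpha+\beta}\,\langle\cdot,\cdot\rangle|_{\Lambda^2\C^n}+\frac n{\lceil n/2\rceil\alpha+\lfloor n/2\rfloor\beta}\,\langle\cdot,\cdot\rangle|_{\R J},
\]
where $\alpha>0$ and $\alpha+\beta>0$. For $\beta\ne0$ the first two summands are scaled differently. These metrics are therefore not among the deformations of the standard metric along commuting subgroups treated in \cite{AH}.

\begin{thm}
Put $c_i(\lambda)=\lambda_i(\lambda_i+2n+1-2i)$. Every highest weight $\lambda$ of $\Spin(2n+1)$ contributes to the spectrum of $g_{\alpha,\beta}$ the eigenvalue
\[
\eta(\lambda)=\alpha\sum_{i\text{ odd}}c_i(\lambda)+\beta\sum_{i\text{ even}}c_i(\lambda)
\]
with multiplicity $(2\lambda_n+1)\dim V_\lambda$, and these are all eigenvalues. The first non-zero eigenvalue is
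\[
\eta_1=\min\big\{2n\alpha,\ \ 2n\alpha+(2n-2)\beta,\ \ \eta(\tfrac12,\dots,\tfrac12)\big\}.
\]
\end{thm}
\begin{proof}
The eigenvalues are given by Theorem \ref{thm:main}. Restriction to $\Spin(2n)$ is multiplicity free and governed by interlacing. By \eqref{eq:shape}, the constituents with $\SU(n)$-fixed vectors have $t_i=\lambda_{2i}$. We obtain exactly one fixed line for each $t\in\{-\lambda_n,-\lambda_n+1,\dots,\lambda_n\}$. Hence $\dim V_\lambda^K=2\lambda_n+1$.

For the first eigenvalue, set $c_{n+1}=0$ and write
\[
\eta=\alpha\sum_{i\text{ odd}}(c_i-c_{i+1})+(\alpha+\beta)\sum_{i\text{ even}}c_i .
\]
All terms are non-negative, and $c_i-c_{i+1}\ge2\lambda_{i+1}$ for $i<n$. If $\lambda\neq0$ is integral and $\lambda_2=0$, then $\eta\ge2n\alpha$, with equality at $(1,0,\dots,0)$. If $\lambda$ is integral and $\lambda_2\ge1$, then $\eta\ge2\alpha+(2n-2)(\alpha+\beta)$, with equality at $(1,1,0,\dots,0)$. Among half-integral weights, each term is minimal at $(\frac12,\dots,\frac12)$.
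\end{proof}

\begin{thebibliography}{99}

\bibitem{ACH} I.~Agricola, L.~Cagliero, J.~Henkel, \emph{Explicit Laplace spectra of homogeneous principal bundles}, arXiv:2605.11177.

\bibitem{AH} I.~Agricola, J.~Henkel, \emph{The Laplace-Beltrami spectrum on naturally reductive homogeneous spaces}, arXiv:2503.21416.

\bibitem{AVE} E.~M.~Andreev, E.~B.~Vinberg, A.~G.~Elashvili, \emph{Orbits of greatest dimension in semi-simple linear Lie groups}, Funct. Anal. Appl. 1 (1967).

\bibitem{Besse} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BLP1} R.~G.~Bettiol, E.~A.~Lauret, P.~Piccione, \emph{Full Laplace spectrum of distance spheres in symmetric spaces of rank one}, Bull. Lond. Math. Soc. 54 (2022).

\bibitem{BLP2} R.~G.~Bettiol, E.~A.~Lauret, P.~Piccione, \emph{The first eigenvalue of a homogeneous CROSS}, J. Geom. Anal. 32 (2022).

\bibitem{CCYZ} H.~Chen, Z.~Chen, Z.~Yan, F.~Zhu, \emph{Classification of $G$-g.o.\ metrics on compact homogeneous spaces $G/H$ with $G$ simple}, arXiv:2611.15336.

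\bibitem{CNN} Z.~Chen, Y.~Nikolayevsky, Yu.~Nikonorov, \emph{Compact geodesic orbit spaces with a simple isotropy group}, Ann. Global Anal. Geom. 63 (2023).

\bibitem{GW} R.~Goodman, N.~R.~Wallach, \emph{Symmetry, representations, and invariants}, Springer, 2009.

\bibitem{Jov} B.~Jovanovi\'c, \emph{Geodesic flows on Riemannian g.o.\ spaces}, Regul. Chaotic Dyn. 16 (2011).

\bibitem{Knop} F.~Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. 140 (1994).

\bibitem{Kostant} B.~Kostant, \emph{On differential geometry and homogeneous spaces II}, Proc. Nat. Acad. Sci. U.S.A. 42 (1956).

\bibitem{KV} O.~Kowalski, L.~Vanhecke, \emph{Riemannian manifolds with homogeneous geodesics}, Boll. Un. Mat. Ital. B (7) 5 (1991).

\bibitem{LMTW} E.~Lerman, E.~Meinrenken, S.~Tolman, C.~Woodward, \emph{Non-abelian convexity by symplectic cuts}, Topology 37 (1998).

\bibitem{Losev} I.~V.~Losev, \emph{Computation of the Cartan spaces of affine homogeneous spaces}, Sb. Math. 198 (2007). Numbering as in arXiv:math/0606101.

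\bibitem{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem{OT} T.~Ochiai, T.~Takahashi, \emph{The group of isometries of a left invariant Riemannian metric on a Lie group}, Math. Ann. 223 (1976).

\bibitem{Schl} H.~Schlichtkrull, \emph{One-dimensional $K$-types in finite dimensional representations of semisimple Lie groups: a generalization of Helgason's theorem}, Math. Scand. 54 (1984).

\bibitem{Schwarz} G.~W.~Schwarz, \emph{Lifting smooth homotopies of orbit spaces}, Publ. Math. IH\'ES 51 (1980).

\bibitem{Souris} N.~P.~Souris, \emph{On a class of geodesic orbit spaces with abelian isotropy subgroup}, arXiv:2004.12390.

\bibitem{Szenthe} J.~Szenthe, \emph{Sur la connection naturelle \`a torsion nulle}, Acta Sci. Math. (Szeged) 38 (1976).

\bibitem{Tamaru} H.~Tamaru, \emph{Riemannian g.o.\ spaces fibered over irreducible symmetric spaces}, Osaka J. Math. 36 (1999).

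\end{thebibliography}

\end{document}
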